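\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\def\Ai{{\rm Ai}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\diag{\mathop{\rm diag}\nolimits}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{pro}{PROPOSITION}
\newtheorem{cor}{COROLLARY}
\newtheorem{lem}{LEMMA}
\newtheorem{thm}{THEOREM}
\numberwithin{equation}{section}

\title{Directed landscape conditioned on disjoint geodesics and the Painlev\'e XXXIV transcendents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\hrule\vskip .3cm
\noindent{\bf Abstract } We condition the directed landscape on the rare event that $k$ disjoint geodesics join two short intervals, and identify the limit for every $k\ge2$. The passage time converges in total variation to the Painlev\'e XXXIV law of a largest GUE eigenvalue of multiplicity $k$. The multi-path line ensemble converges to an Airy line ensemble whose top $k$ lines meet at a point, and the magnified Airy sheet converges to an independent last passage model with $k$ lines. We also prove that the mixed derivatives of the multi-path Airy sheets are the local times of the gaps between layers, which is a zero-temperature form of the two-dimensional Toda equation. This gives the exact law of the landscape at a typical pair of points joined by two disjoint geodesics. Its density is $(F''''-4sF''+2F')/6$, where $F$ is the GUE Tracy--Widom distribution.

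\vskip .2cm
\noindent{\it Keywords: directed landscape, Airy sheet, Painlev\'e XXXIV equation, conditioned Gaussian unitary ensemble, shock measure, jeu de taquin}
\vskip .3cm\hrule

\section{Introduction and statement of results}

Let $\cL(x,r;y,t)$ be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}, the scaling limit of last passage percolation in the Kardar--Parisi--Zhang class. Its value is the length of a longest path, or geodesic, from $(x,r)$ to $(y,t)$. Let $S_j(x,y)$ be the largest total length of $j$ paths from $(x,0)$ to $(y,1)$ that meet only at their endpoints, and define the layers
\[
L_j=S_j-S_{j-1},\qquad S_0=0,\qquad L=(L_1,L_2,\dots).
\]
Then $S=L_1$ is the Airy sheet. By Dauvergne and Zhang \cite{DZ}, $L(0,\cdot)$ has the law of the parabolic Airy line ensemble $\cA$. The points $\xi_j=\cA_j(0)$ form the determinantal process with kernel
\[
K(x,y)=\int_0^\infty\Ai(x+u)\Ai(y+u)\,du ,
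\]
the soft edge limit of the Gaussian unitary ensemble (GUE). In particular $S(0,0)$ has the Tracy--Widom law \cite{TW}.

Conditioning the GUE on an eigenvalue of multiplicity $\alpha$ at $t$, and deleting each of the others with probability $\omega$, leads to the Hankel determinant $H_n(t;\alpha,\omega)$ of the weight $e^{-x^2}|x-t|^{2\alpha}(1_{x\le t}+\omega1_{x>t})$. After work of Forrester and Witte \cite{FW} and of Its, Kuijlaars and \"Ostensson \cite{IKO}, Wu, Xu and Zhao \cite[Theorem 3]{WXZ} proved that
\begin{equation}\label{WXZ}
\frac{d}{dt}\ln H_n(t;\alpha,\omega)=\sqrt{2n}\Big(2\alpha+\frac{\sigma(s;\alpha,\omega)}{n^{1/3}}+O(n^{-2/3})\Big),\qquad t=\sqrt{2n}+\frac{s}{\sqrt2\,n^{1/6}} .
\end{equation}
Here $\sigma$ is the solution of
\[
(\sigma'')^2+4(\sigma')^3-4s(\sigma')^2+4\sigma\sigma'=4\alpha^2
\]
specified in \cite[Theorem 1]{WXZ}, and $-\sigma'$ is a Painlev\'e XXXIV transcendent. The case $\alpha=\omega=0$ is the Tracy--Widom law, which owes much of its importance to random growth. One may ask whether the conditioned laws have such a meaning too.

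In \cite{H}, Hammond bounded by $\eps^{(k^2-1)/2+o(1)}$ the probability that $k$ disjoint geodesics of Brownian last passage percolation join two intervals of scaled length $\eps$. He conjectured that the exponent is sharp. Dauvergne and Syed \cite[Theorem 1.5]{DS} recently proved a lower bound $c\,\eps^{(k^2-1)/2}$ in the directed landscape. To our knowledge, no limit law under this conditioning has been published for any $k\ge2$.

In \cite{BGH}, Bates, Ganguly and Hammond studied the positive measure $\partial_x\partial_yS$, now called the shock measure. Its support is the set of pairs $(x,y)$ joined by two geodesics that meet only at their endpoints, and it has Hausdorff dimension $1/2$. Ganguly and Hegde \cite{GH} compared its projections with Brownian local time, and Dauvergne and Pankratz \cite{DP} showed that the gap $L_1-L_2$ encodes the geodesic networks. At positive temperature, the multi-path partition functions solve the two-dimensional Toda equation \cite{OW,LW}.

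We show that disjoint geodesics are governed by the transcendents in \eqref{WXZ}. The multiplicity $\alpha$ is the number of geodesics, and the thinning parameter $\omega$ is a generating variable for the layers.

\subsection{Statement of main results}

\subsubsection{The tau functions and the pinched Airy line ensemble}

Let $0\le\omega<1$ and $\gamma=1-\omega$, and let $K_s$ be the operator with kernel $K$ on $L^2(s,\infty)$. Put $F(s;\omega)=\det(I-\gamma K_s)$ and
\begin{equation}\label{tau}
\tau_k(s;\omega)=F(s;\omega)\det\left[\frac{\langle\Ai^{(p)},(I-\gamma K_s)^{-1}\Ai^{(q)}\rangle_{L^2(s,\infty)}}{p!\,q!}\right]_{p,q=0}^{k-1}.
\end{equation}

\begin{pro}\label{P1}
The function $\tau_k(\cdot;\omega)$ is positive and integrable on $\mathbb R$, and $(\ln\tau_k)'=\sigma(\cdot;k,\omega)$. For $k=2$, with $F=F(s;\omega)$,
\begin{equation}\label{tau2}
\tau_2(s;\omega)=\frac{F''''-4sF''+2F'}{12\gamma^2},\qquad \int_{\mathbb R}\tau_2(s;\omega)\,ds=\frac1{2\gamma^2}.
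\end{equation}
\end{pro}

This proposition assembles known ingredients. The first identity in \eqref{tau2} is a linear form of the kind found by Shinault and Tracy and by Bornemann; see \cite{Bo}. For $\omega=0$ the integral is the small-gap coefficient of Perret and Schehr \cite{PS}.

Write $\WW_k=\{z\in\mathbb R^k:z_1\ge\dots\ge z_k\}$, $\one=(1,\dots,1)$ and $\Delta(z)=\prod_{i<j}(z_i-z_j)$. Line ensembles carry the topology of locally uniform convergence of each line.

\begin{pro}\label{P2}
The conditional law of $\cA$ given $(\xi_1,\dots,\xi_k)=z$ has a unique version $\mathbf P^z$ that is weakly continuous on all of $\WW_k$.
\end{pro}

We call $\mathbf P^{s\one}$ the law of the Airy line ensemble with $k$ lines pinched at height $s$. The proof shows that it is the edge limit of Dyson's Brownian motion passing through the ensemble of \cite{WXZ} with $\alpha=k$ and $\omega=0$.

\subsubsection{The landscape conditioned on $k$ disjoint geodesics}

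Fix $k\ge2$ and $a,b>0$, and put $Q=[-a,0]\times[0,b]$ and $d=(k^2-1)/2$. Let $D_k^\eps$ be the event that there are $k$ pairwise disjoint geodesics, each from a point of $[-\eps a,0]\times\{0\}$ to a point of $[0,\eps b]\times\{1\}$. Define
\[
S^\eps(x,y)=\eps^{-1/2}\big(S(\eps x,\eps y)-S(0,0)\big),\quad (x,y)\in Q,\qquad M_k=\int_{\mathbb R}\tau_k(s;0)\,ds .
\]
In Section \ref{model} we construct, from Brownian last passage percolation with $k$ lines, a constant $c_k(a,b)\in(0,\infty)$ and a probability law $\mathbf Q_k$ on $C(Q)$.

\begin{thm}\label{T1}
As $\eps\to0$, conditionally on $D_k^\eps$, the triple $\big(S(0,0),L(0,\cdot),S^\eps\big)$ converges in law to a triple $(\zeta,\cA^*,S^*)$ with the following distribution.
\begin{description}
\item(a) $\zeta$ has density $\tau_k(s;0)/M_k$, which is proportional to $\exp\int_0^s\sigma(t;k,0)\,dt$.
\item(b) Given $\zeta=s$, the ensemble $\cA^*$ has law $\mathbf P^{s\one}$.
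\item(c) $S^*$ has law $\mathbf Q_k$ and is independent of $(\zeta,\cA^*)$.
\end{description}
The pair $(S(0,0),S^\eps)$ converges in total variation, and $\PP(D_k^\eps)\sim c_k(a,b)M_k\,\eps^{d}$.
\end{thm}

The limits (a) and (b) do not depend on the shape of $Q$. For $k\ge3$ the constant $c_k$ is a Brownian integral that we have not evaluated. For $k=2$ everything is explicit.

\begin{cor}\label{C1}
We have $\PP(D_2^\eps)\sim\sqrt{8/\pi}\,(a\sqrt b+b\sqrt a)\,\eps^{3/2}$, and the limiting conditional density of $S(0,0)$ is
\begin{equation}\label{dens}
\tfrac16\big(F''''(s)-4sF''(s)+2F'(s)\big),
\end{equation}
where $F=F(\cdot;0)$ is the Tracy--Widom distribution. The mean of \eqref{dens} is $5/3$ times the Tracy--Widom mean.
\end{cor}

\subsubsection{The Toda equation and the law at a shock}

For a function $G$ and a rectangle $R=[x,x']\times[y,y']$, write
\[
\square G(R)=G(x,y)+G(x',y')-G(x,y')-G(x',y).
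\]
One has $\square S_j\ge0$, so $\mu_j=\partial_x\partial_yS_j$ is a positive measure. The shock measure is $\mu_1$.

\begin{thm}\label{T2}
For every $j\ge1$ and every rectangle $R$,
\begin{equation}\label{toda}
\mu_j(R)=\lim_{\delta\to0}\frac{12}{\delta^3}\iint_R1\{L_j(x,y)-L_{j+1}(x,y)<\delta\}\,dx\,dy\qquad\text{in }L^1 .
\end{equation}
\end{thm}

Thus $\partial_x\partial_yL_j=\mu_j-\mu_{j-1}$, where $\mu_j$ is the local time at zero of $L_j-L_{j+1}$. This is the Toda system $\partial_x\partial_yq_j=e^{q_{j+1}-q_j}-e^{q_j-q_{j-1}}$ with each exponential replaced by a local time.

The landscape seen from $(x,y)$ is, with $c=y-x$,
\[
\cL^{x,y}(u,r;v,t)=\cL(u+x+cr,r;\,v+x+ct,t)+2c(v-u)+c^2(t-r).
\]
For fixed $(x,y)$ it has the law of $\cL$ \cite[Lemma 10.2]{DOV}. Its $j$th layer at $(0,0)$ equals $L_j(x,y)+(x-y)^2$.

\begin{thm}\label{T3}
For every rectangle $R$ of area $|R|>0$, Borel set $A\subset\mathbb R$ and $\omega\in[0,1)$,
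\begin{equation}\label{palm}
\sum_{j\ge1}\omega^{j-1}\,\EE\,\mu_j\big\{(x,y)\in R:\ L_j(x,y)+(x-y)^2\in A\big\}=4|R|\int_A\tau_2(s;\omega)\,ds .
\end{equation}
In particular, under the Palm law of the shock measure, $S(x,y)+(x-y)^2$ has exactly the density \eqref{dens}. Moreover, the law of the whole landscape conditioned on $L_j(0,0)-L_{j+1}(0,0)<\delta$ converges weakly, as $\delta\to0$, to the Palm law
\[
\Theta\longmapsto\frac1{2j|R|}\,\EE\int_R\Theta(\cL^{x,y})\,\mu_j(dx\,dy).
\]
\end{thm}

Section \ref{S2} treats the Airy line ensemble near a multiple point and proves Proposition \ref{P2}. Section \ref{S3} contains the main tool, a decoupling lemma: a block of layers that does not touch its neighbours on a rectangle is an explicit function of its values on two sides. The theorems are proved in Section \ref{S4}, and Proposition \ref{P1} in the Appendix. Constants $C,c$ may depend on $j,k,a,b,\omega$, and $|\cdot|$ is the maximum norm on vectors.

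\section{The Airy line ensemble near a multiple point}\label{S2}

We use three known facts.
\begin{description}
\item(A1) Let $H(u)$ be the standard $n\times n$ Hermitian Brownian motion, with eigenvalues $h_1(u)\ge\dots\ge h_n(u)$. Then $\cA^n_i(t)=n^{1/6}\big(h_i(1+2tn^{-1/3})-2\sqrt n-2tn^{1/6}\big)$ converges in law to $\cA$, and $\cA(t)+t^2\one$ is stationary \cite{CH}.
\item(A2) Given all the other values of $\cA$, consecutive lines on a compact interval are Brownian bridges of variance $2$, conditioned to avoid each other and the neighbouring lines \cite{CH}.
\item(A3) On $[0,1]$, the law of $(\cA_i-\cA_i(0))_{i\le k}$ has a bounded density with respect to that of $k$ independent Brownian motions of variance $2$ \cite[Corollary 1.3]{DW}.
\end{description}

Let $p_{j,k}$ be the density of $(\xi_j,\dots,\xi_{j+k-1})$, and put
\[
g_k(z;\omega)=\Delta(z)^{-2}\sum_{j\ge1}\omega^{j-1}p_{j,k}(z).
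\]

\begin{lem}\label{L1}
The function $g_k$ extends to a positive continuous function on $\WW_k$, with
\begin{equation}\label{gbound}
g_k(s\one;\omega)=\tau_k(s;\omega),\qquad g_k(z;\omega)\le C(1+z_1-z_k)^Ce^{-|z_1|}.
\end{equation}
Consequently, for $\delta,\delta'\le1$,
\begin{equation}\label{small}
\PP(\xi_j-\xi_{j+k-1}\le\delta)\le C\delta^{k^2-1},\qquad
\PP(\xi_1-\xi_k\le\delta,\ \xi_k-\xi_{k+1}\le\delta')\le C\delta^{k^2-1}\delta' .
\end{equation}
\end{lem}

\begin{proof}
Let $a_x=\Ai(x+\cdot)\in L^2(0,\infty)$, so that $K(x,y)=\langle a_x,a_y\rangle$. Put $\chi=\gamma1_{(z_1,\infty)}+1_{(z_k,z_1)}$ and $J=\int\chi(x)\,a_x\otimes a_x\,dx$. The operator $\int_s^\infty a_x\otimes a_x\,dx$ has kernel $K(s+u,s+v)$, so it is a translate of $K_s$. Hence $J\ge0$ and $\|J\|\le\|K_{z_k}\|<1$. Let $\rho_m$ be the correlation functions of the Airy points. Inclusion--exclusion and Fredholm's formula for minors give
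\begin{equation}\label{jan}
\begin{split}
\Delta(z)^2g_k(z;\omega)&=\sum_{m\ge0}\frac{(-1)^m}{m!}\int_{\mathbb R^m}\rho_{k+m}(z,x)\prod_{i=1}^m\chi(x_i)\,dx\\
&=\det(I-J)\det\big[\langle a_{z_p},(I-J)^{-1}a_{z_q}\rangle\big]_{p,q=1}^k .
\end{split}
\end{equation}
Division by $\Delta(z)^2$ replaces $a_{z_p}$ by the divided difference $b_p$ of $x\mapsto a_x$ at $z_1,\dots,z_p$. The $b_p$ are continuous in $z\in\WW_k$, and $J$ is continuous in trace norm. The $b_p$ are linearly independent, because the functions $\Ai^{(m)}(x+\cdot)$ have distinct orders of decay at infinity. At $z=s\one$ we have $b_{p+1}=\Ai^{(p)}(s+\cdot)/p!$. This proves positivity, continuity and the first part of \eqref{gbound}.

Let $t_1\ge t_2\ge\cdots$ be the eigenvalues of $J$. The $k$th exterior power of $(I-J)^{-1}$ has norm $\prod_{i\le k}(1-t_i)^{-1}$. Therefore
\[
g_k\le\prod_{i>k}(1-t_i)\prod_{p\le k}\|b_p\|^2\le e^{k-\tr J}\,K(z_1,z_1)\cdot C(1+|z_k|)^C .
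\]
As $z_1\to+\infty$ we have $K(z_1,z_1)\le Ce^{-cz_1^{3/2}}$. As $z_1\to-\infty$ it grows polynomially, while $\tr J\ge\gamma\int_{z_1}^\infty K(x,x)\,dx\ge c|z_1|^{3/2}$. This completes \eqref{gbound}. Integrating that bound with $\omega=1/2$, for $k$ and for $k+1$ points, gives \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
We use a monotone coupling in the manner of \cite{CH}. Given that the top $k$ eigenvalues of $H(1)$ are $w\in\WW_k$, the others have density proportional to
\[
\Delta(x)^2\prod_{i,m}(w_i-x_m)^2\prod_me^{-x_m^2/2},\qquad w_k>x_1>\dots>x_{n-k}.
\]
This makes sense when some $w_i$ coincide. Given all the other eigenvalues $y=(y_i)$, a single $x_m$ has density proportional to $e^{-x^2/2}\prod_i(x-y_i)^2$ between its neighbours. Its quantiles are nondecreasing in $y$, since the likelihood ratios are monotone. Replacing $y$ by $y+\eta\one$, $\eta>0$, translates the density by $\eta$ and multiplies it by a decreasing exponential, so the quantiles increase by at most $\eta$. They are therefore $1$-Lipschitz in $y$.

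Run the Gibbs samplers for $w$ and $w'$ with common uniform variables, from configurations at distance at most $|w-w'|$. That bound is preserved, and in the limit we obtain a coupling of the two spectra with the same bound. Given the spectrum $v$ of $H(1)$, the eigenvalue process has the law of that of $\min(u,1)\diag(v)+\widetilde H(u)$, where $\widetilde H(u)=H(u)-\min(u,1)H(1)$ is independent of $v$. By Weyl's inequality it is $1$-Lipschitz in $v$. Thus the conditional laws $\mathbf P_n^z$ and $\mathbf P_n^{z'}$ of $\cA^n$, given its top $k$ values at time $0$, can be coupled within uniform distance $|z-z'|$.

For bounded Lipschitz $\Theta$, the functions $z\mapsto\mathbf P_n^z(\Theta)$ are therefore equicontinuous. By (A1), every subsequential limit is a continuous version of $\EE[\Theta(\cA)\mid(\xi_1,\dots,\xi_k)=z]$. There is only one such version, because $g_k(\cdot;0)>0$. Using a countable convergence-determining family of $\Theta$, we see that $\mathbf P^z_n$ converges to the conditional law of $\cA$ for almost every $z$. The maps $z\mapsto\mathbf P^z_n$ are equicontinuous in the complete Prokhorov metric, so they converge for every $z$, to a continuous limit.
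\end{proof}

\section{Local analysis of the multi-path Airy sheet}\label{S3}

\subsection{Last passage values and the growth rule}

Let $f=(f_1,\dots,f_n)$ be continuous on an interval. A path from $u$ to $v$ is a nonincreasing step function $\pi:[u,v]\to\{1,\dots,n\}$. Its weight is the sum over $i$ of the increment of $f_i$ on $\{\pi=i\}$. Two paths are disjoint if they agree at only finitely many times. Define $\lambda^f(u,v)\in\WW_n$ by letting $\lambda^f_1+\dots+\lambda^f_j$ be the largest total weight of $j$ disjoint paths. The following properties come directly from the definition.
\begin{description}
\item(P1) The map $f\mapsto\lambda^f$ is Lipschitz in the uniform norm and positively homogeneous, and it commutes with increasing time changes. For a scalar function $\theta$ we have $\lambda^{f+\theta\one}(u,v)=\lambda^f(u,v)+(\theta(v)-\theta(u))\one$. Also $\sum_i\lambda_i^f(u,v)=\sum_i(f_i(v)-f_i(u))$.
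\item(P2) If $f^*_i(t)=-f_{n+1-i}(-t)$, then $\lambda^{f^*}(u,v)=\lambda^f(-v,-u)$.
\item(P3) If $f$ takes values in $\WW_n$ and $f(u)=0$, then $\lambda^f(u,v)=f(v)$. Indeed, a path ending on line $i$ has weight at most $f_i(v)$.
\end{description}
For $n$ independent standard Brownian motions $B$, the process $\lambda^B(0,\cdot)$ has the law of the eigenvalues of $H$ \cite{OY}. By \cite[Theorems 1.2 and 1.6]{DZ},
\begin{equation}\label{conv}
n^{1/6}\Big[\lambda^B\big(2xn^{-1/3},1+2yn^{-1/3}\big)-\big(2\sqrt n+2(y-x)n^{1/6}\big)\one\Big]\longrightarrow L(x,y)
\end{equation}
in law, locally uniformly and jointly for all layers.

We call $f$ a word if its domain is divided into intervals, the letters, on each of which one $f_i$ increases linearly by $1$ and the others are constant. Between endpoints of letters, $\lambda^f$ is the Robinson--Schensted shape of the factor, by Greene's theorem. We need the local rule of Sch\"utzenberger's jeu de taquin; see Fomin's appendix to \cite[Chapter 7]{St}.
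\begin{description}
\item(G) Let $w$ be a word and $l,r$ letters. The shapes of $lw$ and $wr$ each add one cell to the shape of $w$, and they lie in the shape of $lwr$, which adds two. If these two cells are adjacent, $lw$ and $wr$ have the same shape. Otherwise their shapes differ.
\end{description}
So the shapes of $w$, $lw$ and $lwr$ determine that of $wr$. In particular, the shapes of the prefixes of a word determine the shapes of all its factors.

Every continuous $f$ is, up to an additive constant, a uniform limit of functions $\delta f^\delta+\theta_\delta\one$, where $f^\delta$ is a word, $\theta_\delta$ is scalar and $\delta\to0$. To see this, approximate $f$ by a piecewise linear function, add a common linear function to make all coordinates increasing, and approximate the result by a staircase.

\subsection{The decoupling lemma}

Put $T=a+b$. The values of a function $G$ on two sides of $Q$ are recorded by
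\[
\partial G(t)=G(-t,0)\quad(0\le t\le a),\qquad \partial G(t)=G(-a,t-a)\quad(a\le t\le T).
\]
Let $Z:[0,T]\to\WW_k$ be continuous, and extend it by $Z(t)=(1+t)Z(0)$ to $[-1,0]$. By (P2) and (P3),
\begin{equation}\label{suffix}
\lambda^{Z^*}(-t,1)=Z(t),\qquad0\le t\le a .
\end{equation}
Hence the function $e$ given by $e(t)=\lambda^{Z^*}(-a,t)$ on $[-a,1]$, and by $e(1+y)=Z(a+y)$ for $0\le y\le b$, is continuous. Define
\[
\Phi_k[Z](x,y)=\lambda^e(x,1+y),\qquad (x,y)\in Q .
\]
By (P1), $\Phi_k$ is Lipschitz and commutes with dilations of $Z$ and of $Q$. Adding $\theta\one$ to $Z$ adds $(\theta(-x)+\theta(a+y)-\theta(a))\one$ to $\Phi_k[Z]$. A constant $Z\equiv z$ gives $\Phi_k[Z]\equiv z$.

Let $\Lambda=(\Lambda_1,\Lambda_2,\dots)$ be functions on $Q$. We say that the block $I=\{p+1,\dots,p+k\}$ is \emph{separated} if $\Lambda_p>\Lambda_{p+1}$ and $\Lambda_{p+k}>\Lambda_{p+k+1}$ on all of $Q$. A condition involving a nonexistent index is void. Write $\Lambda_I=(\Lambda_i)_{i\in I}$.

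\begin{lem}\label{L2}
Let $f:[-a,1+b]\to\mathbb R^n$ be continuous and let $\Lambda(x,y)=\lambda^f(x,1+y)$. If the block $I$ of size $k$ is separated, then
\begin{equation}\label{dec}
\Lambda_I=\Phi_k[\partial\Lambda_I]\qquad\text{on }Q .
\end{equation}
\end{lem}

\begin{proof}
It suffices to prove \eqref{dec} up to an error bounded in terms of $n$, for words in which $0$ and $1$ are endpoints of letters. Indeed, both sides are continuous and homogeneous in $f$, they change in the same way when $\theta\one$ is added to $f$, and separation is an open condition. The approximation described above then removes the error.

For a word, the endpoints of the letters divide $Q$ into a grid, and (G) holds on each small rectangle. Two adjacent cells added to a shape $\kappa$ lie in one row, or in rows $i,i+1$ with $\kappa_i=\kappa_{i+1}$. By separation, they are both inside or both outside the rows of $I$. If the cells are not adjacent, each letter adds the same cell on the two opposite sides of the small rectangle. So a given letter adds a cell to the rows of $I$ either everywhere in the grid or nowhere. Call it active in the first case.

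The array $\Lambda_I$ does not change across inactive letters, and it obeys (G) for pairs of active ones. The function $Z=\partial\Lambda_I$ shows which letters are active. Applying (G) repeatedly, starting from the corner $(-a,0)$, we see that $Z$ determines $\Lambda_I$ on the grid.

We now exhibit this array. Replace $Z$ by its linear interpolation between grid points. On $[-1,0]$, replace it by a chain of partitions that grows one cell at a time from $0$ to $Z(0)$ and stays within distance $1$ of the segment. This changes $Z$ by $O(1)$ and makes it a word in $k$ letters, with pauses at the inactive letters. Then $Z^*$ is such a word too, and so is $e$ after one more interpolation.

By (P3), the words $e$ and $Z^*$ have the same prefix shapes on $[-a,1]$, hence the same factor shapes there. So \eqref{suffix} gives $\lambda^e(-t,1)=Z(t)$ at grid points, while (P3) gives $\lambda^e(-a,1+y)=Z(a+y)$. Thus $\lambda^e(x,1+y)$ obeys (G) and has the same boundary values as $\Lambda_I$. The two arrays agree on the grid, and the Lipschitz property gives \eqref{dec} up to $O(1)$.
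\end{proof}

The construction of $e$ uses the Robinson--Schensted isometry that underlies \cite{DOV}. A closely related description of the Airy sheet by line ensemble values on a compact interval is the down-the-middle isometry of \cite{DS}. We do not use that result. Lemma \ref{L2} applies to a block at any depth, which Theorem \ref{T2} requires.

\subsection{Passage to the Airy sheet}

A staircase is a curve $t\mapsto(x(t),y(t))$, $t\in\mathbb R$, made of finitely many horizontal and vertical pieces, with $x$ nonincreasing, $y$ nondecreasing and $y-x=t$. From now on $\ell=\ln(1/\eps)$. A quantity is \emph{negligible} if it is $O(\eps^m)$ for every $m$, and an event is negligible if its probability is.

\begin{lem}\label{L3}
\begin{description}
\item(a) Almost surely $\square S_j\ge0$ for all $j$, and \eqref{dec} holds for $L$ on every rectangle, translated to the form $Q$, and for every block separated there.
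\item(b) Along a fixed staircase, $L$ has the law of $\cA$.
\item(c) The event that $L_j$ oscillates by more than $\ell\sqrt\eps$ on a given rectangle with sides $O(\eps)$ is negligible, uniformly over rectangles in a compact set.
\end{description}
\end{lem}

\begin{proof}
(a) For words, (G) shows that $\square(\Lambda_1+\dots+\Lambda_j)$ is $0$ or $1$ on each small rectangle. This inequality and Lemma \ref{L2} hold for the left side of \eqref{conv}. They pass to the limit in a coupling where \eqref{conv} holds almost surely.

(b) This is an instance of shift invariance \cite{BGW,Dh,DS}, and we recall a proof. Add independent uniform letters to a word, on the left or the right in any prescribed order. Column insertion and row insertion are both bijections from pairs (tableau of shape $\kappa$, letter) onto tableaux whose shape adds one cell to $\kappa$. By induction, the insertion tableau is uniform given the sequence of shapes, and the law of that sequence does not depend on the order. Donsker's theorem and (P1) give the same statement for $\lambda^B$ along nested intervals, first for the traceless part of $B$ and then after adding back its independent trace. Now apply \eqref{conv}.

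(c) Translate the rectangle to the form $Q$. Since $\square S_i\ge0$, the difference $S_i(x,y)-S_i(x,0)$ lies between its values on the two vertical sides. So the oscillation of $L_j$ is at most a constant times the largest oscillation of $L_1,\dots,L_j$ on the sides. By (b), (A3) and stationarity, the probability in question is at most $Ce^{-c\ell^2}$.
\end{proof}

\subsection{The model with $k$ lines}\label{model}

Let $\cC_k$ be the open set of continuous functions $G$ on a rectangle for which there are $x_1<\dots<x_k$ and $y_1<\dots<y_k$ with
\begin{equation}\label{chain}
\square G\big([x_i,x_{i+1}]\times[y_i,y_{i+1}]\big)>0,\qquad1\le i<k .
\end{equation}
Suppose that $G$ is a last passage value, across functions or in the landscape. In the first case draw paths as planar curves from the last line to the first. If optimal paths for $(x_i,y_i)$ and $(x_{i+1},y_{i+1})$ met, exchanging their tails would contradict \eqref{chain}. So \eqref{chain} forces $k$ ordered disjoint optimal paths. In particular, a last passage value across fewer than $k$ lines is not in $\cC_k$. With \eqref{dec} this gives
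\begin{equation}\label{rank}
\Lambda_1\in\cC_k\quad\Longrightarrow\quad\text{no block $\{1,\dots,m\}$ with $m<k$ is separated},
\end{equation}
both for the arrays of Lemma \ref{L2} and for $L$.

Let $\varphi[Z]$ be the first component of $\Phi_k[Z]$, and put $E=\{Z:\varphi[Z]\in\cC_k\}$. Let $\mathbf D_z$ be the law on $[0,T]$ of Dyson's Brownian motion from $z$, that is, of the eigenvalues of $\diag(z)+H(2t)$ with $H$ of size $k$. Define
\[
\mathbf N_k=\int_{0=z_1>z_2>\dots>z_k}\Delta(z)^2\,\mathbf D_z\,dz_2\cdots dz_k,\qquad c_k(a,b)=\mathbf N_k(E),
\]
and let $\mathbf Q_k$ be the law of $\varphi[Z]$ under $\mathbf N_k(\,\cdot\mid E)$.

\begin{lem}\label{L4}
If $Z\in E$, then $Z_1(0)-Z_k(0)\le C\sup_t|Z(t)-Z(0)|$. Moreover $\mathbf D_z(E)\le Ce^{-c(z_1-z_k)^2}$, $0<c_k(a,b)<\infty$, and
\[
c_2(a,b)=4\sqrt{2/\pi}\,(a\sqrt b+b\sqrt a).
\]
\end{lem}

\begin{proof}
We have $|\Phi_k[Z]-Z(0)|\le C\sup_t|Z(t)-Z(0)|$, so the first claim follows from \eqref{rank}. Weyl's inequality then gives the Gaussian bound, and hence $c_k<\infty$.

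Let $B$ consist of $k$ independent Brownian motions of variance $2$, and let $\Lambda(x,y)=\lambda^B(x,1+y)$. Lemma \ref{L2} with $n=k$ gives $\Lambda=\Phi_k[\partial\Lambda]$. By the proof of Lemma \ref{L3}(b), $\partial\Lambda$ has law $\mathbf D_z$ given $\Lambda(0,0)=z$, and $\Lambda(0,0)$ has a positive density. Hence $c_k>0$ as soon as $\PP(\Lambda_1\in\cC_k)>0$. Wiener measure has full support, so one example is enough.

Choose $-a<x_1<\dots<x_k<0<y_1<\dots<y_k<b$. Let $f_i$ increase by $k+1-i$ just after $x_i$ and by $i$ just before $1+y_i$, and be constant otherwise. A path collects at most one increment on each side, and the right one lies on a line of index no larger than the left one. Therefore $\lambda_1^f(x_i,1+y_j)=k+1+\min(j-i,0)$, which satisfies \eqref{chain}.

For $k=2$ put $W=B_2-B_1$, a Brownian motion of variance $4$, and $M=\max_{[0,1]}W$. Let $m(x)=\max_{[x,1]}W-M$ and $m'(y)=\max_{[0,1+y]}W-M$. Then
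\begin{equation}\label{two}
\begin{gathered}
\Lambda_1(x,y)=B_1(1+y)-B_2(x)+M+\max(m(x),m'(y)),\\
\square\Lambda_1(Q)=\min(m(-a),m'(b)).
\end{gathered}
\end{equation}
Put $u=M-W(0)$ and $v=M-W(1)$. The gap $\Lambda_1-\Lambda_2$ at $(0,0)$ is $u+v$. By the reflection principle, the density of $(u,v)$ depends only on $u+v$. So $\mathbf N_2$ corresponds to the measure $(u+v)\,du\,dv$. By \eqref{two}, $\Lambda_1\in\cC_2$ exactly when $U>u$ and $V>v$, where $U,V$ are maxima of independent copies of $W$ over times $a,b$. Hence $c_2=\frac12\EE(U^2V+UV^2)$. Finally, $\EE U=2\sqrt{2a/\pi}$ and $\EE U^2=4a$, and similarly for $V$.
\end{proof}

\begin{lem}\label{L5}
For $k=2$ and $\Lambda$ as in the preceding proof, $12\delta^{-3}$ times the area of $\{\Lambda_1-\Lambda_2<\delta\}\subset Q$ converges in probability to $\square\Lambda_1(Q)$ as $\delta\to0$.
\end{lem}

\begin{proof}
Consider all $x\le0\le y$, and put $q(x)=M+m(x)-W(x)$ and $q'(y)=M+m'(y)-W(1+y)$. These are nonnegative, and \eqref{two} and (P1) give
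\[
\Lambda_1-\Lambda_2=|m-m'|+q+q' .
\]
Once $W$ has reached the level $M$ on each side, $(m,q)$ and $(m',q')$ are independent copies of the running maximum of a Brownian motion together with its distance below that maximum. By L\'evy's theorem and Tanaka's formula, the occupation measure of each has mean $\frac12\,dm\,dq$ on $(0,\infty)^2$.

For $i\ge2$, let $Y_i$ be the area of the set where $\Lambda_1-\Lambda_2<\delta$ and $(i-1)\delta<m\le i\delta$. By the strong Markov property and Brownian scaling, $(\delta^{-4}Y_i)$ is a stationary $2$-dependent sequence whose law does not depend on $\delta$. Its mean is
\[
\tfrac14\,{\rm vol}\{(t,q,q'):\ q,q'>0,\ |t|+q+q'<1\}=\tfrac1{12}.
\]
The part of the set with $m\le\delta$ has expected area $O(\delta^4)$, because a Brownian motion spends expected time $O(\delta^2)$ within $O(\delta)$ of a level before hitting it.

Let $A_\delta(r)$ be the area of $\{\Lambda_1-\Lambda_2<\delta,\ m\le r\}$. The law of large numbers gives $12\delta^{-3}A_\delta(r)\to\max(r,0)$ in probability, and by monotonicity this holds locally uniformly in $r$. Put $r_*=\min(m(-a),m'(b))$. Since $|m-m'|<\delta$ on the set, its area inside $Q$ lies between $A_\delta(r_*-2\delta)$ and $A_\delta(r_*+\delta)$. Now use \eqref{two}.
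\end{proof}

\section{Proof of the main theorems}\label{S4}

\subsection{Proof of Theorem \ref{T1}: the conditional limit}

Let $\Theta$ be a bounded Lipschitz function of finitely many lines on a compact interval. Let $G$ be a measurable function on $\mathbb R\times C(Q)$ with $|G|\le1$. We show that, uniformly in $G$,
\begin{equation}\label{main}
\begin{split}
&\eps^{-d}\,\EE\big[G(S(0,0),S^\eps)\,\Theta(L(0,\cdot));\,D_k^\eps\big]\\
&\qquad\longrightarrow\int_{\mathbb R}\tau_k(s;0)\,\mathbf P^{s\one}(\Theta)\int_EG(s,\varphi[Z])\,\mathbf N_k(dZ)\,ds .
\end{split}
\end{equation}
This contains every assertion of the theorem. Steps 1--3 prove \eqref{main} with $\{S^\eps\in\cC_k\}$ in place of $D_k^\eps$, and Step 4 compares the two events.

\medskip\noindent\emph{Step 1: reduction to $k$ lines.}
Consider the staircase equal to $(0,t)$ for $t\le0$, to $(-t,0)$ for $0\le t\le\eps a$, and to $(-\eps a,t-\eps a)$ for $t\ge\eps a$. By Lemma \ref{L3}(b) we may take $\cA$ to be $L$ along it, so that $\xi_j=L_j(0,0)$. Put $X=(\cA_1,\dots,\cA_k)$, $h=\sqrt\eps$ and
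\[
Z^\eps(t)=\eps^{-1/2}\big(X(\eps t)-\xi_1\one\big),\qquad0\le t\le T .
\]
Let $\Omega$ be the event that $L_1,\dots,L_{k+1}$ oscillate by at most $\ell\sqrt\eps$ on $\eps Q$, and that $\cA_1,\dots,\cA_{k+1}$ oscillate by at most $\ell\sqrt h$ on $[0,h]$. Its complement is negligible. For a large constant $C_0$, let
\[
\mathcal B=\{\xi_1-\xi_k\le C_0\ell\sqrt\eps\},\qquad \mathcal B'=\{\xi_k-\xi_{k+1}\le4\ell\sqrt h\}.
\]
By \eqref{small},
\begin{equation}\label{BB}
\PP(\mathcal B)=O(\ell^{2d}\eps^d),\qquad \PP(\mathcal B\cap\mathcal B')=O(\ell^{2d+1}\eps^{d+1/4})=o(\eps^d).
\end{equation}
On $\Omega$, each of the events $\{S^\eps\in\cC_k\}$ and $\{Z^\eps\in E\}$ implies $\mathcal B$, by \eqref{rank} and Lemma \ref{L4}. On $\Omega\setminus\mathcal B'$ the block $\{1,\dots,k\}$ is separated on $\eps Q$, so $S^\eps=\varphi[Z^\eps]$ by Lemma \ref{L3}(a).

Let $\mathcal F$ be generated by all values of $\cA$ other than those of $X$ on $(0,h)$. Let $\Gamma\in\mathcal F$ be the event that $\mathcal B$ holds, that $|X(h)-X(0)|\le\ell\sqrt h$, and that $\cA_{k+1}\le\xi_k-3\ell\sqrt h$ on $[0,h]$. Then $(\Omega\cap\mathcal B)\setminus\mathcal B'\subset\Gamma\subset\mathcal B$, so $\PP(\mathcal B\setminus\Gamma)=o(\eps^d)$.

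Let $\widetilde\cA$ be the $\mathcal F$-measurable ensemble obtained by interpolating $X$ linearly on $[0,h]$. Apply Lemma \ref{L3}(c) to $O(1/\eps)$ rectangles. It shows that, off a negligible event, $\Theta(L(0,\cdot))$, $\Theta(\cA)$ and $\Theta(\widetilde\cA)$ differ by $O(\ell\eps^{1/4})$. By \eqref{BB}, an error of this size on $\mathcal B$ contributes $o(\eps^d)$. The expectation to be computed is therefore
\begin{equation}\label{step1}
\EE\big[\Theta(\widetilde\cA)\,1_\Gamma\,G(\xi_1,\varphi[Z^\eps])\,1_E(Z^\eps)\big]+o(\eps^d).
\end{equation}

\medskip\noindent\emph{Step 2: the top lines move as Dyson's Brownian motion.}
We claim that on $\Gamma$ the law of $Z^\eps$ given $\mathcal F$ is within $O(\ell\eps^{1/4})$ of $\mathbf D_{Z^\eps(0)}$ in total variation.

By (A2), $X$ on $[0,h]$ consists of nonintersecting bridges conditioned to stay above $\cA_{k+1}$. Without that last condition, it is Dyson's Brownian motion conditioned on its endpoint. It is thus the eigenvalue process of a Hermitian Brownian bridge from $\diag X(0)$ to a random matrix $Y$ with spectrum $X(h)$. By Weyl's inequality, the lowest eigenvalue stays above $\xi_k-2\ell\sqrt h$ off a negligible event. So the condition involving $\cA_{k+1}$ may be dropped.

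On $\Gamma$ we have $\|Y-\diag X(0)\|\le C\ell\sqrt h$, since both matrices are that close to $\xi_1I$. Given $Y$, compare the bridge with the free matrix Brownian motion on $[0,\eps T]$. They have the same conditional law given the value at time $\eps T$. These values are Gaussian, with variance ratio $1-\eps T/h$, and their means differ by $O(\ell\sqrt{\eps/h})$ standard deviations. Since $\sqrt{\eps/h}=\eps^{1/4}$, the claim follows.

Put $\psi(s,z)=\int_EG(s,\varphi[Z])\,\mathbf D_z(dZ)$. By the claim and \eqref{BB}, we may replace the last two factors in \eqref{step1} by $\psi(\xi_1,Z^\eps(0))$, and then $\widetilde\cA$ by $\cA$. Off $\mathcal B$ the factor $\psi$ is negligible, by Lemma \ref{L4}, so $1_\Gamma$ may be removed too. Hence \eqref{step1} equals
\[
\EE\big[\Theta(\cA)\,\psi(\xi_1,Z^\eps(0))\big]+o(\eps^d).
\]

\medskip\noindent\emph{Step 3: the initial positions.}
Condition on $X(0)=s\one+\sqrt\eps\,z$, where $z_1=0$. The Jacobian and the Vandermonde factor contribute $\eps^{(k-1)/2}\eps^{k(k-1)/2}=\eps^d$. So the last expectation is
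\[
\eps^d\iint\mathbf P^{s\one+\sqrt\eps z}(\Theta)\,g_k(s\one+\sqrt\eps z;0)\,\psi(s,z)\,\Delta(z)^2\,dz_2\cdots dz_k\,ds .
\]
By Proposition \ref{P2} and Lemma \ref{L1}, the product of the first two factors tends to $\mathbf P^{s\one}(\Theta)\tau_k(s;0)$ and is bounded by $C(1+|z|)^Ce^{-|s|}$. Also $|\psi|\le Ce^{-c|z|^2}$. Dominated convergence gives the right side of \eqref{main}, uniformly in $G$. In particular,
\begin{equation}\label{PC}
\PP(S^\eps\in\cC_k)\sim c_k(a,b)M_k\,\eps^d .
\end{equation}

\medskip\noindent\emph{Step 4: return to geodesics.}
We saw in Section \ref{model} that $\{S^\eps\in\cC_k\}\subset D_k^\eps$. For the other direction we use the following result of Bhatia \cite{Bh} and Dauvergne \cite{D27}. Almost surely, the restriction of any geodesic to a compact interval inside its open time interval is the unique geodesic between its endpoints.

Suppose that the geodesics for $(x,y)$ and $(x',y')$, with $x<x'$ and $y<y'$, are unique and disjoint. Geodesics for $(x,y')$ and $(x',y)$ must cross. Exchanging their tails gives paths for $(x,y)$ and $(x',y')$ that meet, and so are not both geodesics. Hence the inequality in \eqref{chain} is strict.

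Fix $r>1$. On $D_k^\eps$, restrict the $k$ geodesics to $[\eta,1-\eta]$. For all small $\eta$, their endpoints lie in the rectangle obtained by dilating $\eps Q$ about its centre by $r(1-2\eta)^{2/3}$. Hence $\cL(\cdot,\eta;\cdot,1-\eta)$ belongs to $\cC_k$ on that rectangle. By the scaling and stationarity of $\cL$ \cite[Lemma 10.2]{DOV}, this event has probability $\PP(S^{r\eps}\in\cC_k)$ for each $\eta$. Fatou's lemma gives $\PP(D_k^\eps)\le\PP(S^{r\eps}\in\cC_k)$. Using \eqref{PC} and letting $r\downarrow1$, we find that $D_k^\eps$ and $\{S^\eps\in\cC_k\}$ differ by an event of probability $o(\eps^d)$. This proves \eqref{main}. \qed

\medskip
Corollary \ref{C1} follows from Lemma \ref{L4}, \eqref{tau2} and, for the mean, \eqref{ibp}.

\subsection{Proof of Theorem \ref{T2}: the Toda equation}

Let $\nu_j^\delta$ be the measure $12\delta^{-3}1\{L_j-L_{j+1}<\delta\}\,dx\,dy$. We first show that $\nu_j^\delta(R)\to\mu_j(R)$ in probability.

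Divide $R$ into $N^2$ congruent rectangles, and put $\eps=1/N$. Call one of them good if $L_1,\dots,L_{j+2}$ oscillate by at most $\ell\sqrt\eps$ on it, and if at its lower right corner no three consecutive ones among these layers lie within $4\ell\sqrt\eps$ of each other. By Lemma \ref{L3} and \eqref{small} with $k=3$, a rectangle fails to be good with probability $O(\ell^8\eps^4)$. So all $N^2$ are good with probability tending to $1$ as $N\to\infty$. It suffices to prove the convergence, for fixed $N$, on the event that a given small rectangle $R'$ is good.

Suppose first that $L_j-L_{j+1}>2\ell\sqrt\eps$ at the corner. Then $\{1,\dots,j\}$ is separated on $R'$. By \eqref{dec} and the last part of (P1), $S_j$ is a function of $x$ plus a function of $y$ there, so $\mu_j(R')=0$. Also $\nu^\delta_j(R')=0$ for small $\delta$.

Otherwise both $\{1,\dots,j-1\}$ and $\{j,j+1\}$ are separated. Then $\mu_j(R')=\square L_j(R')$ and $(L_j,L_{j+1})=\Phi_2[Z]$, where $Z=\partial(L_j,L_{j+1})$. By Lemma \ref{L3}(b) and (A2), the law of $Z$ is absolutely continuous with respect to Wiener measure with Lebesgue starting point, restricted to nonintersecting pairs. That measure is equivalent to the law of $\partial\Lambda$ in Lemma \ref{L5}. Convergence in probability is preserved under an absolutely continuous change of measure, so Lemma \ref{L5} gives the claim.

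To obtain convergence in $L^1$ we compare expectations. Since $\EE S_j(x,y)$ is a constant minus $j(x-y)^2$, we have $\EE\mu_j(R)=2j|R|$. For bounded continuous $\phi$, Lemma \ref{L1} and dominated convergence give
\begin{equation}\label{mean}
\begin{split}
\sum_j\omega^{j-1}\,\EE\int_R\phi\big(L_j+(x-y)^2\big)\,d\nu_j^\delta
&=\frac{12|R|}{\delta^3}\int_{\mathbb R}\int_0^\delta\phi(s)\,t^2g_2\big((s,s-t);\omega\big)\,dt\,ds\\
&\longrightarrow4|R|\int_{\mathbb R}\phi(s)\tau_2(s;\omega)\,ds .
\end{split}
\end{equation}
For $\phi=1$, the limit is $2|R|/(1-\omega)^2$ by \eqref{tau2}, and this equals $\sum_j\omega^{j-1}\EE\mu_j(R)$. Apply Scheff\'e's lemma to the product of $\PP$ with the weights $\omega^{j-1}$. It gives
\begin{equation}\label{L1conv}
\sum_j\omega^{j-1}\,\EE\big|\nu_j^\delta(R)-\mu_j(R)\big|\longrightarrow0,\qquad0\le\omega<1,
\end{equation}
and \eqref{toda} follows. \qed

\subsection{Proof of Theorem \ref{T3}: the law at a shock}

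Let $f$ be a random continuous function on $R$, bounded by a constant. Approximate it by step functions on fine grids. By \eqref{L1conv}, applied to each cell, and the uniform integrability of $\nu_j^\delta(R)$, we get $\int_Rf\,d\nu_j^\delta\to\int_Rf\,d\mu_j$ in $L^1$.

Take $f=\phi(L_j+(x-y)^2)$. By \eqref{L1conv} we may sum over $j$ with weights $\omega^{j-1}$, and comparison with \eqref{mean} proves \eqref{palm}. For $\omega=0$, division by $\EE\mu_1(R)=2|R|$ gives the density $2\tau_2(s;0)$, which is \eqref{dens}.

Next take $f(x,y)=\Theta(\cL^{x,y})$, with $\Theta$ bounded and continuous for locally uniform convergence. Since $\cL^{x,y}$ has the law of $\cL$,
\[
\frac{12|R|}{\delta^3}\,\EE\big[\Theta(\cL);\,L_j(0,0)-L_{j+1}(0,0)<\delta\big]=\EE\int_Rf\,d\nu_j^\delta\longrightarrow\EE\int_R\Theta(\cL^{x,y})\,d\mu_j .
\]
Dividing by the same relation for $\Theta=1$ completes the proof. \qed

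\section*{Appendix. Proof of Proposition \ref{P1}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Positivity and integrability are part of Lemma \ref{L1}.

\subsection*{A.1\quad The logarithmic derivative}

Take the GUE of size $n+k$ with weight $e^{-x^2}$, in the variable $s$ of \eqref{WXZ}. Let $\tau_k^{(n)}(s)$ be the analogue of $g_k(s\one;\omega)$ for it. From the joint density of the eigenvalues,
\[
\tau_k^{(n)}(s)=C_n\,e^{-kt^2}H_n(t;k,\omega),
\]
with $C_n$ independent of $s$. By \eqref{WXZ}, $(\ln\tau_k^{(n)})'(s)=\sigma(s;k,\omega)+O(n^{-1/3})$.

On the other hand, $\tau_k^{(n)}$ is given by the confluent limit of the series in \eqref{jan}, with the scaled Hermite kernel in place of $K$. That kernel converges to $K$ together with each of its derivatives, with bounds $O(e^{-x-y})$ uniform in $n$ for $x,y$ bounded below; see \cite{Bo}. By Hadamard's inequality, the series and its derivative in $s$ converge to those for $K$. Since $\tau_k>0$, we obtain $(\ln\tau_k)'=\sigma(\cdot;k,\omega)$.

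\subsection*{A.2\quad The case $k=2$}

Let $u,v,w$ be $\gamma$ times the entries $(0,0)$, $(0,1)$, $(1,1)$ of the matrix in \eqref{tau}. Let $q$ and $p$ be the values at $s$ of $\sqrt\gamma(I-\gamma K_s)^{-1}\Ai$ and $\sqrt\gamma(I-\gamma K_s)^{-1}\Ai'$. All five functions decay at $+\infty$. The calculus of Tracy and Widom \cite{TW} gives
\begin{gather*}
F'=uF,\qquad u'=-q^2,\qquad v'=-pq,\qquad w'=-p^2,\\
p=q'+uq,\qquad q''=sq+2q^3,\qquad u=(q')^2-sq^2-q^4 .
\end{gather*}
Differentiation confirms that $v=\frac12(u^2-q^2)$ and $w=\frac13u^3-uq^2-\frac13(2qq'+su)$. Hence
\[
12\gamma^2\tau_2/F=12(uw-v^2)=u^4-6u^2q^2-8uqq'-4su^2-3q^4 .
\]
The same relations give $F''/F=u^2-q^2$ and
\[
F''''/F=u^4-6u^2q^2-8uqq'-3q^4-4sq^2-2u .
\]
So $(F''''-4sF''+2F')/F$ is the same polynomial, which proves the first part of \eqref{tau2}.

The function $F$ is the distribution function of the largest point that survives thinning. It has all moments, since $1-\tr K_s\le F\le e^{-\gamma\tr K_s}$. For smooth $\phi$ with compact support, integration by parts gives
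\begin{equation}\label{ibp}
12\gamma^2\int\phi\,\tau_2\,ds=\int\big(-\phi'''+4s\phi'+6\phi\big)\,dF .
\end{equation}
By cutting off, this extends to polynomials. The choice $\phi=1$ gives the integral in \eqref{tau2}. The choice $\phi=s$ gives the ratio of means $10/6$ stated in Corollary \ref{C1}. \qed

\end{document}
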